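\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rems}{Remarks}[section]

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\ot}{\otimes}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\GSp}{{\rm GSp}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\LG}{{\rm LG}}
\newcommand{\Fl}{{\rm Fl}}
\newcommand{\bw}{{\textstyle\bigwedge}}
\newcommand{\Mn}{M^{\rm naive}}

\begin{document}

\title{A tableau basis and the flatness of ramified symplectic local models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the naive local model of Rapoport and Zink for a ramified Weil restriction of $\GSp_{2n}$ is flat with reduced special fibre, for every parahoric level and every residue characteristic. This settles a conjecture of G\"ortz, Pappas and Rapoport. The proof rests on a straightening law for the Pl\"ucker coordinates of a symplectic lattice, which gives a basis indexed by tuples of King's symplectic columns.
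\end{abstract}

\maketitle

\section*{Introduction}
Let $F/F_0$ be a totally ramified extension of $p$-adic fields of degree $e$. Rapoport and Zink \cite{RZ} described the singularities of moduli spaces of abelian varieties by means of projective schemes, now called naive local models. The first question about such a model is whether it is flat. Three of the basic cases are the following.
\begin{enumerate}[$\bullet$]
\item The groups $\GL_d$ and $\GSp_{2n}$ with $e=1$. Flatness is due to G\"ortz \cite{Go1,Go2}.
\item The group $\Res_{F/F_0}\GL_d$. Pappas and Rapoport \cite{PR1} found that flatness can fail. They reduced the cases where it was expected to a conjecture on nilpotent matrices, which Muthiah, Weekes and Yacobi proved \cite{MWY}.
\item The group $\Res_{F/F_0}\GSp_{2n}$, which belongs to the Hilbert--Siegel moduli spaces at ramified primes. G\"ortz \cite{Go3} showed that the generic fibre is dense. Flatness was conjectured, see \cite{Go3}, \cite{PR2} and the survey \cite[Sect.~2]{PRS}.
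\end{enumerate}
In this paper we prove the conjecture in the third case, for all $n$, $e$, $p$ and all self-dual lattice chains (Theorem~\ref{thm.flat}). The case $e=1$ is \cite{Go2}. The case $n=1$ goes back to Deligne and Pappas \cite{DP} and is part of the theory for $\GL_d$. We know of no earlier proof for general $n$ and $e$. Pappas and Rapoport \cite{PR2} constructed a flat closed subscheme of the naive model, so what is at stake is whether the original moduli problem already gives that subscheme.

Our starting point is the way in which Tange \cite{Ta}, building on Oehms \cite{Oe}, shows that certain monoid schemes are reduced. One straightens with the divided powers of the symplectic form until only King's standard columns remain. A dimension count in a generic fibre then turns the spanning set into a basis, and reducedness follows. We carry this out for lattices over a polynomial ring. The new point is that the divided powers now yield, up to terms of higher weight, relations between complete symmetric polynomials. These can be handled by a variant of the recursion of Tanisaki \cite{Tn} and Garsia--Procesi \cite{GP}. Only linear forms have to be straightened, because Schubert varieties are linearly defined. That reduction is borrowed from the work on type $A$ in \cite{KLMW} and \cite{MWY}.

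Section~\ref{s.prelim} introduces the schemes of lattices and collects the results we quote on tableaux and Schubert varieties. Section~\ref{s.straight} contains the straightening law. In Section~\ref{s.basis} we show that the standard monomials form a basis and deduce reducedness at a maximal parahoric level. In Section~\ref{s.flat} we pass to arbitrary chains and prove the flatness theorem.

\section{Preliminaries}\label{s.prelim}
Rings are commutative, and $k$ denotes an algebraically closed field of any characteristic. We fix integers $n\ge1$ and $i$ with $0\le i\le n$.

For $a\in\{1,\ldots,2n\}$ put $\zeta(a)=\lceil a/2\rceil$. The {\it weight} of a set or sequence of such numbers is the sum of their values under $\zeta$. A subset $C$ of $\{1,\ldots,2n\}$ is {\it symplectic standard} if $|C\cap\{1,\ldots,2b\}|\le b$ for $b=1,\ldots,n$. We write $c$ for the number of symplectic standard sets of size $n$. Note that $c\ge2$.

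Let $p_C$, $|C|=n$, be the Pl\"ucker coordinates on the Grassmannian ${\rm Gr}(n,2n)$. The products $p_{C_1}\cdots p_{C_m}$ with $C_1\le\cdots\le C_m$ entrywise form a basis of its homogeneous coordinate ring over $\mb Z$. We call such a product a {\it King monomial} if all its columns $C_r$ are symplectic standard, that is, $\ge\{1,3,\ldots,2n-1\}$. We use two classical facts.
\begin{enumerate}[(a)]
\item Over $k$, the quotient $k[\Omega]$ of this ring by the $p_C$ with $C$ not symplectic standard is a domain, and the King monomials form a basis of it. It is the coordinate ring of a Schubert variety $\Omega$, see \cite[Sect.~5, 6]{BV}.
\item The number of King monomials of degree $m$ is the dimension of the irreducible $\Sp_{2n}(\mb C)$-module of highest weight $(m,\ldots,m)$, see \cite{Ki}. In characteristic $0$ this is the dimension of $H^0(\LG,\mc O(m))$, which is the degree $m$ piece of the coordinate ring of the Lagrangian Grassmannian $\LG\subseteq{\rm Gr}(n,2n)$.
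\end{enumerate}

For a ring $R$ let $\Lambda=\Lambda_R=R[t]^{2n}$, with basis $v_1,\ldots,v_{2n}$. Define $\alpha\in\bw^2\Lambda$ and $\beta\in\bw^2\Lambda^*$ by
\begin{equation}\label{eq.forms}
\begin{aligned}
\alpha&=\sum_{b\le i}v_{2b-1}\wedge v_{2b}+t\sum_{b>i}v_{2b-1}\wedge v_{2b}\,,\\
\beta&=t\sum_{b\le i}v^*_{2b-1}\wedge v^*_{2b}+\sum_{b>i}v^*_{2b-1}\wedge v^*_{2b}\,.
\end{aligned}
\end{equation}
We view them as alternating forms on $\Lambda^*$ and $\Lambda$, and use the same letters for their Gram matrices. Then $\alpha\beta=-t\cdot{\rm id}$.

Put $S=\mb Z[z_1,\ldots,z_e]$ and $Q=(t-z_1)\cdots(t-z_e)$. For an $S$-algebra $R$, consider the $R[t]$-submodules $L$ with $Q\Lambda\subseteq L\subseteq\Lambda$ such that $W=\Lambda/L$ is projective of rank $ne$ over $R$. Since $W$ has a resolution $0\to W[t]\to W[t]\to W\to0$, Schanuel's lemma shows that $L$ is finitely generated and projective over $R[t]$. So its exterior powers over $R[t]$ embed in those of $\Lambda$. We let $\mc Z_e(R)$ be the set of those $L$ for which
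\begin{equation}\label{eq.Z}
\beta(L,L)\subseteq QR[t]\qquad\text{and}\qquad Q\alpha\in\bw^2L\,.
\end{equation}
The first condition says that $\beta$ vanishes modulo $Q$ on $L/Q\Lambda$. The second says that $\alpha$ vanishes modulo $Q$ on its annihilator $QL^*/Q\Lambda^*$. Hence $\mc Z_e$ is a closed subscheme of the Grassmannian of rank $ne$ quotients of the free $S$-module $\Lambda_S/Q\Lambda_S$. Its Pl\"ucker line bundle is $\mc L=\det W$. We write $Z_e$ for the fibre of $\mc Z_e$ over the $k$-point $z_1=\cdots=z_e=0$.

Give $t$ and the $z_r$ degree $1$, the $v_{2b}$ with $b>i$ degree $-1$, and the other $v_a$ degree $0$. Then $\alpha$, $\beta$ and $Q$ are homogeneous. So the scaling action of $\mb G_m$ on $\Spec S$ lifts to $\mc Z_e$ and to $\mc L$.

\begin{lem}\label{lem.normal}
Let $L\in\mc Z_e(R)$. Locally on $\Spec R[t]$, the module $L$ has a basis in which $Q\alpha$ and $Q^{-1}\beta$ are given by the formulas \eqref{eq.forms}.
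\end{lem}

\begin{proof}
Put $\alpha'=Q\alpha$ and $\beta'=Q^{-1}\beta$. It suffices to work over a local ring of $R[t]$. In dual bases of $L$ and $L^*$ we have $\alpha'\beta'=-t\cdot{\rm id}$. If $t$ is a unit, then $\beta'$ is perfect and determines $\alpha'$, and we rescale a symplectic basis.

Otherwise the residue field is a residue field $\kappa$ of $R$. Over $\kappa[t]$ the determinant of $\beta'$ has degree $2ne+2i-2ne=2i$, and its elementary divisors divide $t$. So the reductions of $\beta'$ and $\alpha'$ have ranks $2n-2i$ and $2i$. Splitting off $n-i$ hyperbolic planes we get $\beta'={\rm diag}(\beta_1,J)$, where $J$ denotes a standard symplectic matrix of the appropriate size. This forces $\alpha'={\rm diag}(\alpha_1,tJ)$, and $\alpha_1$ is invertible by the rank count. We change the first $2i$ basis vectors so that $\alpha_1=J$. Then $\beta_1=tJ$.
\end{proof}

For a $k$-algebra $R$, let $\Fl^e(R)$ be the set of $R[[t]]$-lattices in $R((t))^{2n}$ which locally on $\Spec R$ have the form $gR[[t]]^{2n}$ with $g^T\beta g=t^e\beta$. Then $\Fl^e$ is a partial affine flag variety of the group $\Sp(\beta)\cong\Sp_{2n}$ over $k((t))$. By Lemma~\ref{lem.normal}, completion at $t$ identifies $Z_e$ with the closed subscheme of $\Fl^e$ given by $t^e\Lambda\subseteq L\subseteq\Lambda$. The bundle $\mc L$ extends, as the determinant of $\Lambda$ relative to $L$, to an ample line bundle on $\Fl^e$. Multiplication by $t$ is an isomorphism $\Fl^e\to\Fl^{e+2}$ which preserves $\mc L$.

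We fix an Iwahori subgroup $\mc B$ which stabilises $k[[t]]^{2n}$, with pro-unipotent radical $\mc U$. A {\it Schubert variety} is the closure of a $\mc B$-orbit, with its reduced structure.

\begin{thm}\label{thm.known}
Let $X$ be a Schubert variety in a partial affine flag variety $\Fl$ of $\Sp_{2n}$ over $k$, and let $\mc L$ be an ample line bundle on $\Fl$.
\begin{enumerate}[{\rm(i)}]
\item Every closed subscheme of $\Fl$ of finite type is a subscheme of some Schubert variety.
\item $X$ is normal and Cohen--Macaulay. Scheme-theoretic intersections of Schubert varieties are reduced.
\item $H^r(X,\mc L)=0$ for $r>0$. If $X$ is the image of a twisted product of Schubert varieties under the multiplication map $f$, then $Rf_*\mc O=\mc O_X$.
\item If $X'\supseteq X$ is a Schubert variety, then $X$ is the zero scheme of the sections in $H^0(X',\mc L)$ which vanish on $X$.
\item If $k$ has characteristic $0$, then the space of $\mc U$-fixed vectors in $H^0(X,\mc L)^*$ has dimension one.
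\end{enumerate}
\end{thm}

All of this is known. Assertion (i) is the reducedness of $\Fl$, see \cite{Fa} and \cite[Sect.~6]{PR3}. For (ii) and (iii) see \cite{Ma}, \cite{Fa} and \cite[Sect.~8, 9]{PR3}; the last reference also identifies these varieties with the Kac--Moody Schubert varieties. The statement on $f$ follows from the same statement for Demazure varieties, since one of these covers the twisted product. Assertion (iv) is due to Ramanathan \cite{Ra} in finite type. For Kac--Moody groups it follows from Littelmann's standard monomial theory \cite{Li}: a monomial which is standard on $X'$ but not on $X$ has a factor that vanishes on $X$. Finally, (v) holds because $H^0(X,\mc L)^*$ is a Demazure submodule of an irreducible highest weight module, see \cite[Ch.~8]{Ku}.

We also note that a given Schubert variety lies in every Schubert variety of sufficiently large dimension. Indeed, the proper parabolic subgroups of the affine Weyl group are finite, so every long enough segment of a reduced word contains all simple reflections.

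\section{Symplectic straightening for lattices}\label{s.straight}
Put $N=ne$. Let $\mathbf a=(a_1\le\cdots\le a_N)$ be a sequence in $\{1,\ldots,2n\}$ and let $\mathbf j=(j_1,\ldots,j_N)$ be a sequence of integers $\ge0$. The image of
$$t^{j_1}v_{a_1}\wedge\cdots\wedge t^{j_N}v_{a_N}$$
in $\bw^N_RW$ defines a section $[\mathbf a\,|\,\mathbf j]\in H^0(\mc Z_e,\mc L)$, which we call a {\it monomial}. Monomials are always understood to carry their labels $(\mathbf a,\mathbf j)$. The {\it weight} of the monomial is that of $\mathbf a$, and its {\it $t$-degree} is $\sum_lj_l$. It is {\it ordered} if all $j_l<e$, and $j_l>j_{l+1}$ whenever $a_l=a_{l+1}$. Up to sign, the ordered monomials are the Pl\"ucker coordinates. We denote the $S$-span of the monomials by $P$.

Suppose that all $j_l<e$. We define $e$-tuples $\xi^0,\ldots,\xi^N$,, whose positions are numbered $0,\ldots,e-1$. The tuple $\xi^0$ is zero. To obtain $\xi^l$, add $1$ to the entry of $\xi^{l-1}$ in position $j_l$ and rearrange the entries in weakly increasing order. An ordered monomial is {\it standard} if, for every $l$, all entries of $\xi^l$ are $\le\zeta(a_l)$.

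\begin{lem}\label{lem.count}
The standard monomials are in bijection with the $e$-tuples of symplectic standard sets of size $n$. In particular, there are $c^e$ of them.
\end{lem}

\begin{proof}
An ordered monomial amounts to subsets $J_a=\{j_l\,|\,a_l=a\}$ of $\{0,\ldots,e-1\}$, $1\le a\le2n$, of total size $N$. Raising position $j$ of a weakly increasing tuple and rearranging does not change the positions below $j$. As $J_a$ is read in decreasing order, the steps with $a_l=a$ together have the effect of raising all positions in $J_a$ at once and then rearranging.

Start with $e$ empty sets $C_1,\ldots,C_e$. For $a=1,\ldots,2n$ in turn, list the sets by increasing size, breaking ties by their index, and add $a$ to those whose position is in $J_a$. This is a bijection from the ordered monomials to the $e$-tuples of sets of total size $N$. At each stage the sizes of the sets are the entries of the corresponding $\xi^l$. So the monomial is standard if and only if $|C_r\cap\{1,\ldots,a\}|\le\zeta(a)$ for all $r$ and $a$, that is, if and only if all $C_r$ are symplectic standard. They then have size $\le n$, and therefore size $n$.
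\end{proof}

For $J=\{a<a'<\cdots\}$ we put $v_J=v_a\wedge v_{a'}\wedge\cdots$.

\begin{lem}\label{lem.theta}
Let $1\le b\le n$ and $J\subseteq\{1,\ldots,2b\}$. There is an element
$$\theta_{b,J}=v_J+\sum_{J'}f_{J'}(t)v_{J'},\qquad f_{J'}\in\mb Z[t],$$
the sum over sets $J'$ of the same size as $J$ and of greater weight, such that $Q^b\theta_{b,J}\in\bw^{|J|}L$ for all $R$ and all $L\in\mc Z_e(R)$.
\end{lem}

\begin{proof}
Recall that an element of the second exterior power of a finitely generated projective module has divided powers. They are given by Pfaffians and commute with linear maps. The $b^{\rm th}$ divided power of $\alpha$ is
$$\alpha^{(b)}=\sum_{B\subseteq\{1,\ldots,n\},\,|B|=b}t^{|B\cap\{i+1,\ldots,n\}|}\bigwedge_{r\in B}(v_{2r-1}\wedge v_{2r})=t^{\max(b-i,0)}\theta_b\,,$$
where $\theta_b$ is $v_1\wedge\cdots\wedge v_{2b}$ plus terms of greater weight. By Lemma~\ref{lem.normal} the same computation applies locally to $Q\alpha\in\bw^2L$. So $Q^b\alpha^{(b)}=(Q\alpha)^{(b)}$ lies in $t^{\max(b-i,0)}\bw^{2b}L$. Since $t$ is not a zero divisor on $\bw^{2b}\Lambda$, we get $Q^b\theta_b\in\bw^{2b}L$.

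Now contract with the $v_a^*$, $a\in\{1,\ldots,2b\}\setminus J$. These functionals restrict to $L$, so contraction preserves $\bw L$. It lowers the weights of all surviving terms by the same amount. Up to sign, the result is the required element.
\end{proof}

For the next two results we fix $\mathbf a$. Let $P_>$ be the $S$-span of the monomials of greater weight than $\mathbf a$. Define an $S$-linear map
$$\varphi:S[x_1,\ldots,x_N]\to P/P_>\,,\qquad x^{\mathbf j}\mapsto[\mathbf a\,|\,\mathbf j]\,.$$
For $1\le b\le n$ put $T_b=\{l\,|\,\zeta(a_l)\le b\}$. We use a further variable $u$, and expand rational functions as Laurent series in $u^{-1}$.

\begin{prop}\label{prop.rel}
The kernel of $\varphi$ contains the ideal $\mathfrak a$ generated by the $Q(x_l)$ and by the coefficients of the negative powers of $u$ in the series
\begin{equation}\label{eq.series}
\frac{Q(u)^b}{\prod_{l\in T}(u-x_l)}\,,\qquad 1\le b\le n,\quad T\subseteq T_b\,.
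\end{equation}
\end{prop}

\begin{proof}
For the $Q(x_l)$ this holds because $Q$ kills $W$. Let $L\in\mc Z_e(R)$ and put
$$\rho(v_a)=(u-t)^{-1}v_a=\sum_{r\ge0}u^{-r-1}t^rv_a\in W((u^{-1}))\,.$$
Extend $\rho$ to an $R[u]$-algebra homomorphism from the exterior algebra of $R[u]^{2n}$ to $(\bw_RW)((u^{-1}))$. If $y(t)\in L$, then $y(t)$ is zero in $W$, so
$$\rho(y(u))=\frac{y(u)-y(t)}{u-t}$$
is a polynomial in $u$. Hence $\rho(\eta(u))$ is a polynomial in $u$ for every $\eta(t)\in\bw L$. Lemma~\ref{lem.theta} now gives, for $J\subseteq\{1,\ldots,2b\}$,
\begin{equation}\label{eq.key}
Q(u)^b\rho(v_J)\equiv-\sum_{J'}Q(u)^bf_{J'}(u)\rho(v_{J'})
\end{equation}
modulo polynomials in $u$. The coefficients in this relation do not depend on $R$ or $L$.

Multiply \eqref{eq.series} by $x^{\mathbf j}$ and apply $\varphi$ to each coefficient. The result is represented by $Q(u)^b$ times the wedge product defining $[\mathbf a\,|\,\mathbf j]$, in which for each $l\in T$ the $l^{\rm th}$ factor is replaced by
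$$(u-t)^{-1}t^{j_l}v_{a_l}=u^{j_l}\rho(v_{a_l})-\frac{u^{j_l}-t^{j_l}}{u-t}\,v_{a_l}\,.$$
We expand the product. A term in which the same $\rho(v_a)$ occurs twice is zero. Every other term has the form $\pm Q(u)^b\rho(v_J)\wedge w$, where $J\subseteq\{1,\ldots,2b\}$ and $w$ is polynomial in $u$. Moreover, the indices in $J$ together with those of the $v$'s occurring in $w$ make up $\mathbf a$. By \eqref{eq.key}, the coefficients of the negative powers of $u$ in such a term lie in $P_>$.
\end{proof}

Write $h_r(T)$ for the complete symmetric polynomial of degree $r$ in the $x_l$, $l\in T$. Thus $h_0(T)=1$, even for empty $T$, and $h_r(T)=0$ for $r<0$. Let $I\subseteq\mb Z[x_1,\ldots,x_N]$ be the homogeneous ideal generated by the $x_l^e$ and the polynomials
$$h_r(T)\,,\qquad 1\le b\le n,\quad T\subseteq T_b,\quad r>eb-|T|\,.$$
The coefficient of $u^{eb-|T|-r}$ in \eqref{eq.series} is $h_r(T)$ plus terms of lower degree in the $x_l$. It follows that
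\begin{equation}\label{eq.top}
\text{\parbox{.8\textwidth}{every homogeneous element of $I$ is congruent modulo $\mathfrak a$ to a polynomial of lower degree in the $x_l$.}}
\end{equation}

\begin{lem}\label{lem.rec}
Suppose that all $j_l<e$ and that, for some $m$, an entry of $\xi^m$ exceeds $\zeta(a_m)$. Then $x^{\mathbf j}$ is congruent modulo $I$ to a $\mb Z$-linear combination of $x^{\mathbf j'}$ of the same degree, with $\mathbf j'$ lexicographically greater than $\mathbf j$.
\end{lem}

\begin{proof}
For an $e$-tuple $\xi$ and integers $b$ and $s\ge0$ put
$$d(\xi,b,s)=\sum_{\nu=0}^{e-1}\min(b-\xi_\nu,s)-s\,.$$
For $0\le l\le N$ let $I_l$ be the ideal generated by the $h_r(T)$ for which there is a $b\in\{1,\ldots,n\}$ with
$$\{1,\ldots,l\}\subseteq T_b\,,\qquad T\subseteq T_b\setminus\{1,\ldots,l\}\,,\qquad r>d(\xi^l,b,|T|)\,.$$
Then $I_0\subseteq I$. Indeed, put $s=|T|$. If $s\ge b$, then $d(\xi^0,b,s)=eb-s$. If $s<b$, then $d(\xi^0,b,s)=s(e-1)$, and a monomial of greater degree in $s$ variables is divisible by an $e^{\rm th}$ power.

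We claim that, for $l\ge1$,
\begin{equation}\label{eq.step}
x_l^{j_l}I_l\subseteq I_{l-1}+(x_l^{j_l+1})\,.
\end{equation}
Take a generator $h_r(T)$ of $I_l$, with its integer $b$, and put $s=|T|$ and $d=d(\xi^{l-1},b,s)$. Let $q$ be the number of positions $\nu$ with $b-\xi^{l-1}_\nu>s$. Since $\xi^{l-1}$ is weakly increasing, these are the positions $\nu<q$. So $d(\xi^l,b,s)$ equals $d$ if $j_l<q$, and $d-1$ if $j_l\ge q$. As $h_r(T)\in I_{l-1}$ for $r>d$, only the case $j_l\ge q$, $r=d\ge0$ remains. In that case
$$d(\xi^{l-1},b,s+1)=d+q-1<d+j_l\,,$$
so $I_{l-1}$ contains
$$h_{d+j_l}(T\cup\{l\})=\sum_{\nu\ge0}x_l^\nu\,h_{d+j_l-\nu}(T)\,.$$
The terms with $\nu<j_l$ lie in $I_{l-1}$, and those with $\nu>j_l$ are divisible by $x_l^{j_l+1}$. The remaining term is $x_l^{j_l}h_d(T)$. This proves \eqref{eq.step}.

For $b=\zeta(a_m)$ the hypothesis gives $d(\xi^m,b,0)<0$, so $1=h_0(\emptyset)\in I_m$. Applying \eqref{eq.step} repeatedly we get
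$$x_1^{j_1}\cdots x_m^{j_m}\in I+\sum_{l=1}^m\big(x_1^{j_1}\cdots x_{l-1}^{j_{l-1}}x_l^{j_l+1}\big)\,.$$
Multiply by the remaining factors of $x^{\mathbf j}$. All these ideals are homogeneous, and every monomial in the last $m$ of them is lexicographically greater than $x^{\mathbf j}$.
\end{proof}

\begin{thm}\label{thm.straight}
Every monomial $[\mathbf a\,|\,\mathbf j]$ is an $S$-linear combination of standard monomials with the same $\mathbf a$ and standard monomials of greater weight. In particular, the $c^e$ standard monomials span $P$.
\end{thm}

\begin{proof}
Suppose not. Choose a counterexample of maximal weight, then of minimal $t$-degree, and then with $\mathbf j$ lexicographically maximal. By the first choice we may compute modulo $P_>$. If some $j_l\ge e$, then the relation $Q(x_l)$ lowers the $t$-degree. So all $j_l<e$. If the monomial is not ordered, then it is zero, or permuting its factors makes $\mathbf j$ lexicographically greater. So it is ordered and not standard. By Lemma~\ref{lem.rec}, \eqref{eq.top} and Proposition~\ref{prop.rel}, it is then a combination of monomials with the same $\mathbf a$ which have lower $t$-degree, or the same $t$-degree and greater $\mathbf j$. This is a contradiction.
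\end{proof}

We can now treat the case $e=1$. Apart from the base ring, the result is contained in \cite{Go2}. The proof below is the counting argument of \cite[Sect.~2]{Ta}.

\begin{cor}
The scheme $\mc Z_1$ is flat over $\mb Z[z_1]$ and its geometric fibres are integral. On each of them the $c$ standard monomials are linearly independent.
\end{cor}

\begin{proof}
Here the ordered monomials are the $p_C$, and $p_C$ is standard if and only if $C$ is symplectic standard. Let $A$ be the homogeneous coordinate ring of $\mc Z_1$. By Theorem~\ref{thm.straight}, each nonstandard $p_C$ is a combination in $A$ of Pl\"ucker coordinates of greater weight. The straightening relations of the Grassmannian preserve the total weight. So the King monomials span $A$.

Where $z_1$ is invertible, \eqref{eq.Z} just says that $L/Q\Lambda$ is Lagrangian. So the generic fibre is $\LG$, and by (b) the King monomials are independent over $\mb Q(z_1)$. Hence they form a basis of $A$, and $\mc Z_1$ is flat.

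Now take a $k$-point of $\Spec\mb Z[z_1]$ and give $A\ot k$ the decreasing filtration by weight. The associated graded ring is a quotient of $k[\Omega]$. By (a) it has the same Hilbert function, so it equals $k[\Omega]$. Therefore $A\ot k$ is a domain, and it is the homogeneous coordinate ring of the fibre. The remaining assertions follow.
\end{proof}

\section{A tableau basis and reducedness}\label{s.basis}
To count sections we use a version of the splitting model of \cite{PR2}. Put $Q_r=(t-z_1)\cdots(t-z_r)$. Let $\tilde{\mc Z}_e$ be the projective $S$-scheme of chains
$$\Lambda=L_0\supseteq L_1\supseteq\cdots\supseteq L_e$$
such that $(t-z_r)L_{r-1}\subseteq L_r$ and $L_r\in\mc Z_r$ (formed with $Q_r$) for $1\le r\le e$. The last term of the chain gives a morphism $f:\tilde{\mc Z}_e\to\mc Z_e$. We denote the pullback of $\mc L$ by the same letter.

Given $L_{r-1}$, the choice of $L_r$ is the choice of a direct summand of rank $n$ in $L_{r-1}/(t-z_r)L_{r-1}$, subject to two conditions: it is isotropic for $Q_{r-1}^{-1}\beta$, and its annihilator is isotropic for $Q_{r-1}\alpha$. By Lemma~\ref{lem.normal}, these forms are locally given by \eqref{eq.forms} with $t=z_r$. So $\tilde{\mc Z}_e$ is a tower of fibrations, each of which is Zariski locally a base change of $\mc Z_1\to\Spec\mb Z[z_1]$. By the corollary to Theorem~\ref{thm.straight} it is flat over $S$.

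We need two kinds of geometric fibres.
\begin{enumerate}[$\bullet$]
\item If the $z_r$ are distinct and nonzero, then $\Lambda/Q\Lambda$ is the direct sum of the $e$ symplectic spaces $\Lambda/(t-z_r)\Lambda$. The fibre is $\LG^e$, and $\mc L$ is the external product of the bundles $\mc O(1)$.
\item If all $z_r$ are zero, then the fibre is the twisted product $\tilde X_e$ of $e$ copies of $Z_1$. The scheme $Z_1$ is integral and $\mc B$-stable, so it is a Schubert variety. Hence the image $X_e=f(\tilde X_e)\subseteq Z_e$ is a Schubert variety in $\Fl^e$.
\end{enumerate}

\begin{prop}\label{prop.free}
The graded $S$-module $H=H^0(\tilde{\mc Z}_e,\mc L)$ is free of rank $c^e$, and its formation commutes with base change. Its fibre at the $k$-point $z_1=\cdots=z_e=0$ is $H^0(X_e,\mc L)$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm.known}(iii) we have $H^r(\tilde X_e,\mc L)=H^r(X_e,\mc L)$ for all $r$, and this vanishes for $r>0$. The set of points of $\Spec S$ at which the fibre has higher cohomology is closed and $\mb G_m$-stable. It misses the zero section, so it is empty. Hence $H$ is finitely generated and projective, and commutes with base change. Being graded, it has a homogeneous basis. By (b) its rank is $\dim H^0(\LG,\mc O(1))^{\ot e}=c^e$.
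\end{proof}

\begin{thm}\label{thm.basis}
The following holds over any algebraically closed field $k$.
\begin{enumerate}[{\rm(i)}]
\item The standard monomials form a basis of $H^0(X_e,\mc L)$.
\item $Z_e=X_e$ as schemes. In particular, $Z_e$ is integral, normal and Cohen--Macaulay.
\end{enumerate}
\end{thm}

\begin{proof}
(i).\ Pull the $c^e$ standard monomials back to $H$ and express them in a homogeneous basis. The determinant $\Delta\in S$ of the resulting square matrix is homogeneous. We show that $\Delta=\pm1$. By Theorem~\ref{thm.straight}, $\Delta$ is nonzero at a geometric point as soon as the Pl\"ucker coordinates span the corresponding fibre of $H$.

First take the origin in characteristic $0$. The annihilator of the Pl\"ucker coordinates in $H^0(X_e,\mc L)^*$ is $\mc U$-stable. If it is nonzero, then it contains a nonzero $\mc U$-fixed vector. By Theorem~\ref{thm.known}(v), this vector is a multiple of the evaluation at a $\mc B$-fixed point of $X_e$. That is impossible, since the Pl\"ucker coordinates have no common zero. So $\Delta$ does not vanish at the origin. Being homogeneous, it is a nonzero integer.

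Next let $p$ be a prime, and take a point in characteristic $p$ at which the $z_r$ are distinct and nonzero. The span of the Pl\"ucker coordinates on the fibre $\LG^e$ contains all products of Pl\"ucker coordinates of the $e$ factors. By the corollary to Theorem~\ref{thm.straight} it therefore has dimension at least $c^e$, so it is the whole fibre of $H$. Hence $p$ does not divide $\Delta$.

So $\Delta=\pm1$, and (i) follows from Proposition~\ref{prop.free}.

(ii).\ For $r\ge0$ we view $Z_e$ as a subscheme of $Z_{e+2r}$ by means of $L\mapsto t^rL$. This is induced by a linear embedding of Grassmannians. So the Pl\"ucker coordinates of $Z_{e+2r}$ restrict to linear combinations of those of $Z_e$.

The Schubert varieties $X_{e+2r}$ all lie in $\Fl^e\cong\Fl^{e+2r}$. They are pairwise distinct, since $\dim H^0(X_{e+2r},\mc L)=c^{e+2r}$. There are only finitely many Schubert varieties of bounded dimension, so $\dim X_{e+2r}$ tends to infinity. By Theorem~\ref{thm.known}(i) and the last paragraph of Section~\ref{s.prelim}, we can choose $r$ such that $Z_e$ is a subscheme of $X'=X_{e+2r}$.

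Let $s\in H^0(X',\mc L)$ vanish on $X_e$. By (i) for $e+2r$, the section $s$ is a combination of Pl\"ucker coordinates. So by Theorem~\ref{thm.straight} its restriction to the scheme $Z_e$ is a combination of standard monomials. By (i) for $e$, these are independent on $X_e$. So all coefficients are zero, and $s$ vanishes on $Z_e$. Now Theorem~\ref{thm.known}(iv) gives $Z_e\subseteq X_e$. The other inclusion is clear, and the last assertion follows from Theorem~\ref{thm.known}(ii).
\end{proof}

\begin{cor}
The scheme $\mc Z_e$ is flat over $\mb Z[z_1,\ldots,z_e]$.
\end{cor}

\begin{proof}
By Theorems~\ref{thm.basis}(ii) and \ref{thm.known}(iii), the Hilbert polynomial of $Z_e$ is $\chi(\tilde X_e,\mc L^m)$. Since $\tilde{\mc Z}_e$ is flat, this equals the Hilbert polynomial of the generic fibre $\LG^e$ of $\mc Z_e$. Every fibre of $\mc Z_e$ is a specialisation of the generic one. Using the $\mb G_m$-action, it specialises in turn to a fibre over the zero section. By semicontinuity all fibres have the same Hilbert polynomial. As $S$ is a noetherian domain, flatness follows.
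\end{proof}

\section{The flatness theorem for the naive local model}\label{s.flat}
Let $F_0$ be a finite extension of $\mb Q_p$, with $p=2$ allowed, and let $F/F_0$ be totally ramified of degree $e$. Denote the rings of integers by $O_0$ and $O_F$, and let $\pi$ be a uniformiser of $F$. Let $\langle\ ,\ \rangle$ be a nondegenerate alternating $F$-bilinear form on $F^{2n}$. For an $O_F$-lattice $\Gamma$ we write $\Gamma^\vee$ for its dual. It is also the dual for the form ${\rm Tr}_{F/F_0}(\delta\langle\ ,\ \rangle)$, where $\delta$ generates the inverse different. Let $\mathfrak L$ be a nonempty chain of $O_F$-lattices which is stable under multiplication by $\pi^{\pm1}$ and under $\Gamma\mapsto\Gamma^\vee$.

The {\it naive local model} $\Mn$ of \cite{RZ} is the projective $O_0$-scheme whose $R$-points are the families of $O_F\ot_{O_0}R$-submodules $\mc F_\Gamma\subseteq\Gamma\ot_{O_0}R$, $\Gamma\in\mathfrak L$, with the following properties.
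\begin{enumerate}[(1)]
\item Each $\mc F_\Gamma$ is a direct summand of rank $ne$ over $R$.
\item An inclusion $\Gamma\subseteq\Gamma'$ maps $\mc F_\Gamma$ into $\mc F_{\Gamma'}$, and the isomorphism $\pi:\Gamma\to\pi\Gamma$ maps $\mc F_\Gamma$ onto $\mc F_{\pi\Gamma}$.
\item $\mc F_{\Gamma^\vee}$ is the annihilator of $\mc F_\Gamma$ under the trace form.
\item We have $\det(a\,|\,\mc F_\Gamma)={\rm N}_{F/F_0}(a)^n$ as polynomial functions of $a\in O_F$.
\end{enumerate}
Its generic fibre is a form of $\LG^e$. We will use the theorem of G\"ortz that {\it the generic fibre of $\Mn$ is dense}, see \cite{Go3} and \cite[Sect.~2]{PRS}.

\begin{thm}\label{thm.flat}
For all $n$, $e$, $p$ and $\mathfrak L$ the following holds.
\begin{enumerate}[{\rm(i)}]
\item The geometric special fibre of $\Mn$ is reduced. It is a union of Schubert varieties in a partial affine flag variety of $\Sp_{2n}$.
\item $\Mn$ is flat over $O_0$ and normal.
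\end{enumerate}
\end{thm}

\begin{proof}
(i).\ Let $k$ be an algebraic closure of the residue field. Then $O_F\ot_{O_0}k=k[t]/(t^e)$, where $t$ is the image of $\pi$. Choose a symplectic basis of $F^{2n}$ adapted to $\mathfrak L$. Replacing $\pi$ by $t$, we get a self-dual chain of $k[[t]]$-lattices which we again denote by $\mathfrak L$. Modulo $t^e$ it has the same transition maps and pairings as the original chain tensored with $k$. For submodules over $O_F\ot_{O_0}R$, the annihilator under the trace form is the annihilator under $\langle\ ,\ \rangle$.

Let $M'$ be the $k$-scheme defined by (1)--(3). Taking the preimage $L_\Gamma$ of each $\mc F_\Gamma$ identifies its $R$-points with the periodic chains of $R[[t]]$-lattices such that
\begin{equation}\label{eq.chain}
t^e\Gamma_R\subseteq L_\Gamma\subseteq\Gamma_R\,,\qquad L_{\Gamma^\vee}=t^eL_\Gamma^\vee\,,
\end{equation}
and $\Gamma_R/L_\Gamma$ is projective of rank $ne$. Here $\Gamma_R=\Gamma\ot_{k[[t]]}R[[t]]$.

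Call $\Gamma\in\mathfrak L$ a {\it vertex} if $\Gamma\subseteq\Gamma^\vee\subseteq t^{-1}\Gamma$. Every member of $\mathfrak L$ is a multiple of a vertex or of the dual of a vertex. A vertex can be identified with $k[[t]]^{2n}$ in such a way that $\langle\ ,\ \rangle=\beta$, for a suitable $i$. The inclusions $L_\Gamma\subseteq L_{\Gamma^\vee}\subseteq t^{-1}L_\Gamma$ then become the two conditions \eqref{eq.Z} for $Q=t^e$. So $L_\Gamma$ is a point of the scheme $Z_e$ formed with this $i$. We denote that scheme by $Z_\Gamma$.

The chain $(L_\Gamma)$ with the form $t^{-e}\langle\ ,\ \rangle$ is locally isomorphic to $\mathfrak L$. For one vertex $\Gamma$ this is Lemma~\ref{lem.normal}. The other lattices correspond to self-dual flags in the symplectic bundles $L_{\Gamma^\vee}/L_\Gamma$ and $t^{-1}L_\Gamma/L_{\Gamma^\vee}$. Such flags can locally be put in standard position by the Levi subgroup $\Sp_{2i}\times\Sp_{2n-2i}$. All the forms are alternating, so this is valid for $p=2$ as well.

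Thus $M'$ is a closed subscheme of the partial affine flag variety $\Fl_{\mathfrak L}$ of all chains of this kind. On $\Fl_{\mathfrak L}$ the inclusions in \eqref{eq.chain} for $\Gamma$ and for $\Gamma^\vee$ are equivalent, and the condition on the rank is automatic. Therefore, as schemes,
$$M'=\bigcap_{\Gamma\text{ a vertex}}{\rm pr}_\Gamma^{-1}(Z_\Gamma)\,,$$
where ${\rm pr}_\Gamma$ sends a chain to $L_\Gamma$. Take for $\mc B$ an Iwahori subgroup which stabilises all of $\mathfrak L$. By Theorem~\ref{thm.basis}(ii), each $Z_\Gamma$ is a Schubert variety. The projections are smooth and proper with connected fibres, so each ${\rm pr}_\Gamma^{-1}(Z_\Gamma)$ is a Schubert variety too. By Theorem~\ref{thm.known}(ii), $M'$ is reduced, and it is a union of Schubert varieties.

Condition (4) holds at every $k$-point of $M'$, because $t$ acts nilpotently. Since $M'$ is reduced, it holds on $M'$. So $M'$ is the geometric special fibre of $\Mn$.

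(ii).\ Let $\pi_0$ be a uniformiser of $F_0$, and let $\mc I$ be the ideal sheaf of the scheme-theoretic closure of the generic fibre. By G\"ortz's theorem this closure contains every point of the special fibre. That fibre is reduced by (i), so $\mc I\subseteq\pi_0\mc O$. As $\mc O/\mc I$ has no $\pi_0$-torsion, we get $\mc I=\pi_0\mc I$. Now $\mc I$ is coherent and supported on the special fibre, so $\mc I=0$ by Nakayama's lemma. This proves flatness.

Finally, a flat $O_0$-scheme of finite type with smooth generic fibre and reduced special fibre satisfies Serre's conditions $(R_1)$ and $(S_2)$. So $\Mn$ is normal.
\end{proof}

\begin{rems}
1.\ If $F/F_0$ is not totally ramified, then after an unramified base change the naive model is a product of models of the above kind. So it is again flat with reduced special fibre. For odd $p$, the local model diagram of \cite{RZ} now shows that the Hilbert--Siegel moduli schemes defined there are flat at $p$, whatever the ramification and the parahoric level.\\
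2.\ Take $i=0$ and $e=2r$. The big cell around the lattice $t^r\Lambda$ meets $Z_e$ in the scheme of all $g=1+g_1t^{-1}+\cdots+g_rt^{-r}$ with $g^T\beta g=\beta$. By Theorem~\ref{thm.basis}(ii), these quadratic equations generate a prime ideal in every characteristic. This is the case of the coweight $(r,\ldots,r)$ of $\Sp_{2n}$ in the reducedness problem studied in \cite{KMW}. We make no claim about other coweights.\\
3.\ For $i=0$ and in characteristic $0$, the formula $\dim H^0(X_e,\mc L)=c^e$ is a case of the tensor product theorem for affine Demazure modules of Fourier and Littelmann \cite{FL}. What the straightening law adds is that the same number bounds the span of the Pl\"ucker coordinates on the scheme $Z_e$, before it is known to be reduced.
\end{rems}

\end{document}
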